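\documentclass[journal,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,cite}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bs}{\bm{s}}
\newcommand{\bR}{\bm{R}}
\newcommand{\bl}{\bm{\lambda}}
\newcommand{\Ent}{\mathrm{H}}

\begin{document}

\title{The Capacity Region of the Rayleigh Fading MIMO\\ Broadcast Channel without Transmitter CSI}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the capacity region of the $K$-user Gaussian broadcast channel with i.i.d.\ Rayleigh fading that is known to the
receivers but not to the transmitter. The transmitter has $M$ antennas and every receiver has $N$ antennas. The numbers $K$, $M$
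and $N$, the average signal-to-noise ratios (SNRs) of the users and the coherence time are arbitrary. Superposition of white Gaussian
codebooks is optimal, and the strong converse holds. The converse rests on a substitute for the entropy power inequality: for every
input, the power of the white Gaussian input that carries the same mutual information is nonincreasing in the SNR. We prove this by
regarding the channel as a mixture of parallel Gaussian channels, comparing all components with one Gaussian input, and averaging
over the Wishart eigenvalues. For rank-one channels, the same method gives the capacity region for all isotropic fading laws whose
gains are ordered in hazard rate. When the average SNRs are themselves random, quasi-static and known at all terminals, the
$\varepsilon$-capacity region is the $\varepsilon$-outage region.
\end{abstract}

\begin{center}\textbf{Index Terms}\end{center}
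\begin{quote}\small
Broadcast channel, Rayleigh fading, MIMO, capacity region, channel state information, Gaussian optimality, mixed channel, strong converse
\end{quote}

%% ====================================================================
\section{Introduction}
\subsection{Background and Main Results}

A broadcast channel (BC) has one transmitter and several receivers, each of which wants its own message. For Gaussian BCs the
capacity region is known when the channel is fixed \cite{Ber74}, \cite{WSS06}, and when it fades and the transmitter has channel
state information (CSI) \cite{LG01}. In a fast-fading downlink, however, often only the receivers can track the channel. The
capacity region in this situation is a long-standing open problem \cite{TS03}, \cite{TY12}, \cite[Ch.~23]{EK11}.

The problem has remained open even in its most standard instance, where the users experience Rayleigh fading and differ only in
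their average SNRs. This channel is degraded, so superposition coding is optimal, but the optimal distribution of the layers has not
been identified. Without fading, Bergmans \cite{Ber74} showed by the entropy power inequality that the layers may be taken
Gaussian. Tuninetti and Shamai \cite{TS03} raised the question whether this persists under fading. The answer must depend on the
fading law, since Abbe and Zheng \cite{AZ12} found degraded fading BCs for which Gaussian inputs are suboptimal.

Our main result is that Gaussian layers \emph{are} optimal under Rayleigh fading (Theorem~\ref{thm:main}). It holds for any number of
users, any number of transmit antennas and any common number of receive antennas, at all SNRs and all coherence times, and it comes
with a strong converse. The role of the entropy power inequality is taken by a monotonicity property of the \emph{equivalent Gaussian
power} of an input (Theorem~\ref{thm:power}). We also determine the capacity region of rank-one channels for a class of fading laws
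that includes Rician and Nakagami fading (Theorem~\ref{thm:rankone}), and the $\varepsilon$-capacity region when the path gains are
quasi-static (Theorem~\ref{thm:mixed}).

Lemma~\ref{lem:comp} restates known properties of the minimum mean-square error (MMSE), and Lemma~\ref{lem:fano} adapts a method of
Liu, van Handel and Verd\'u \cite{LHV20}. Theorems~\ref{thm:main}--\ref{thm:mixed} are new as far as we know.
Remarks~\ref{rem:earlier}, \ref{rem:crossing} and~\ref{rem:rankone} compare them with earlier work.

\subsection{A Converse by Averaging over Gaussian Components}

In averaging over components, the proof resembles the treatment of the quasi-static fading multiple-access channel by Han and Yagi \cite{HY26}.
They write the fading channel as a mixture of Gaussian components, prove a converse for each component, and integrate over the
state. The integration costs nothing because one Gaussian input is optimal for every component.

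Applied directly to the BC, their approach gives a loose bound. The best division of power among the layers varies from one component to
another, so that separate converses in effect reveal the state to the transmitter. We instead fix \emph{one} Gaussian input as the
reference for all components. A competing input may beat the reference on some components and lose on others, and we keep this
signed gap until after the integration. The gap on a component has a simple monotone structure, and the work lies in showing that
enough of it survives averaging over the eigenvalues of the channel matrix.

\paragraph*{The main line}
In suitable coordinates, every partial derivative of the gap decreases with every eigenvalue (Lemma~\ref{lem:comp}). Conditioning on
one eigenvalue and applying a correlation inequality to the others leaves a function of two variables that is monotone in two
directions (Lemma~\ref{lem:palm}). An inequality for the mean eigenvalue density (Lemmas~\ref{lem:laguerre} and~\ref{lem:interval})
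shows that these two directions suffice for Theorem~\ref{thm:power}. Bergmans' argument then gives the converse.

\subsection{Organization}

Sec.~\ref{sec:model} describes the channel and states the two main theorems. Sec.~\ref{sec:comp} studies a single component,
Sec.~\ref{sec:avg} carries out the averaging, and Sec.~\ref{sec:proof} proves the coding theorem. Secs.~\ref{sec:rankone}
and~\ref{sec:mixed} deal with other fading laws and with quasi-static path gains. Sec.~\ref{sec:conc} lists what remains open.

%% ====================================================================
\section{Fading Broadcast Channel with Receiver CSI}\label{sec:model}
\subsection{Coding System}

Logarithms are natural, $\|\cdot\|$ is the Frobenius norm, and $\Ent(\cdot)$ is entropy. Fix positive integers $K,M,N,T$, a power
$P>0$, and path gains $\ba=(a_1,\ldots,a_K)$, with the users labeled so that $a_1\ge\cdots\ge a_K>0$. In block $i=1,\ldots,n$, the
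input is $X_i\in\C^{M\times T}$ and receiver $k$ observes $O_{k,i}\equiv(H_{k,i},Y_{k,i})$, where
\begin{equation}\label{eq:channel}
Y_{k,i}=\sqrt{a_k}\,H_{k,i}X_i+Z_{k,i}.
\end{equation}
For each $k$, all entries of the matrices $H_{k,i}\in\C^{N\times M}$ and $Z_{k,i}\in\C^{N\times T}$ $(i=1,\ldots,n)$ are i.i.d.\
$\mathcal{CN}(0,1)$. Fading and noise are independent of the messages, but may be dependent across receivers. The case $T=1$ is fast
fading.

A code maps independent uniform messages $J_k\in\{1,\ldots,L_{k,n}\}$ to a codeword satisfying
\begin{equation}\label{eq:cost}
\sum_{i=1}^n\|X_i\|^2\le nTP.
\end{equation}
Receiver $k$ estimates $J_k$ from $O_k^n$. We write $\varepsilon_n$ for the probability that at least one receiver errs.

\begin{definition}\label{def:cap}
A sequence of codes \emph{has rate} $\bR\in\R_+^K$ if $\liminf_n\frac1{nT}\log L_{k,n}\ge R_k$ for every $k$. The
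\emph{$\varepsilon$-capacity region} is the closure of the set of rates of code sequences with $\limsup_n\varepsilon_n\le\varepsilon$.
For $\varepsilon=0$ it is called the \emph{capacity region}. The \emph{strong converse property} holds if $\varepsilon_n\to1$ for
every code sequence that has a rate outside the capacity region.
\end{definition}

\subsection{Capacity Region}

Let $H$ and $Z$ be generic fading and noise matrices as in \eqref{eq:channel}, and put
\begin{equation}
\sfC(t)\equiv\E\log\det(I+tH^*H)\qquad(t\ge0).
\end{equation}
This is a continuous increasing bijection of $[0,\infty)$. Let $\Pi(\ba)$ be the set of $\bR\in\R_+^K$ for which there are
$0=p_0\le p_1\le\cdots\le p_K=P/M$ with
\begin{equation}\label{eq:region}
R_k\le\sfC(a_kp_k)-\sfC(a_kp_{k-1})\qquad(k=1,\ldots,K).
\end{equation}
The set $\Pi(\ba)$ is compact, and lowering a coordinate of one of its points to any nonnegative value gives another of its points.

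\begin{theorem}[Capacity Region]\label{thm:main}
The capacity region of the channel \eqref{eq:channel} is $\Pi(\ba)$, and the strong converse property holds.
\end{theorem}

In particular, the region does not depend on $T$, and neither time sharing nor beamforming is needed.

\begin{remark}[Relation to earlier work]\label{rem:earlier}
The achievability of \eqref{eq:region} is standard. On the converse side, Tse and Yates \cite{TY12} approximated the region of the
two-user scalar channel within a constant number of bits, for arbitrary fading. Jafarian and Vishwanath \cite{JV11} derived outer
bounds for that channel from Costa's entropy power inequality \cite{Cos85}, and obtained a partial characterization of the region
subject to a feasibility condition. Jafar and Goldsmith \cite{JG05} bounded the isotropic channel with single-antenna receivers by a
scalar fading BC. With several receive antennas, the degrees-of-freedom region is known \cite{HJSV12}, \cite{VV12}. For the channel
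\eqref{eq:channel} it is a simplex that does not depend on the path gains. Theorem~\ref{thm:main} gives the exact region at every SNR.
\end{remark}

\subsection{Equivalent Gaussian Power}

Let $(U,X)$ be independent of $(H,Z)$, where $U$ takes values in a standard Borel space, $X\in\C^{M\times T}$ and
$\E\|X\|^2<\infty$. For $a>0$, define
\begin{equation}\label{eq:I}
\cI(a)\equiv\frac1T\,I\bigl(X;\sqrt a\,HX+Z\,\big|\,U,H\bigr).
\end{equation}
The \emph{equivalent Gaussian power} of $(U,X)$ at gain $a$ is the number $p(a)\ge0$ with $\cI(a)=\sfC(a\,p(a))$. If $X$ has i.i.d.\
$\mathcal{CN}(0,p)$ entries and is independent of $U$, then $p(a)=p$ for all $a$.

\begin{theorem}[Monotonicity of the Equivalent Power]\label{thm:power}
For every such pair $(U,X)$, the function $p(a)$ is nonincreasing on $(0,\infty)$.
\end{theorem}

Thus, among all inputs that convey a given amount of information to a weak receiver, the white Gaussian input conveys the most to a
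strong one. The proof occupies the next two sections.

%% ====================================================================
\section{Gaussian Components}\label{sec:comp}

Put $d\equiv\min\{M,N\}$ and $\alpha\equiv|M-N|$. The matrix $H^*H$ has the law of
$V\,\mathrm{diag}(\lambda_1,\ldots,\lambda_d,0,\ldots,0)\,V^*$, where $V$ is a Haar unitary matrix and
$\bl=(\lambda_1,\ldots,\lambda_d)$ is independent of $V$, with density proportional to
\begin{equation}\label{eq:wishart}
\prod_{i=1}^d\lambda_i^\alpha e^{-\lambda_i}\prod_{i<j}(\lambda_i-\lambda_j)^2
\end{equation}
on $(0,\infty)^d$ \cite{Tel99}. The $\lambda_i$ are unordered. Take $(V,\bl)$ independent of $(U,X)$, and let $\tilde X_i$ be the
$i$th row of $V^*X$. The \emph{component} with state $\bs\in[0,\infty)^d$ is the parallel Gaussian channel
\[
\tilde Y_i=\sqrt{s_i}\,\tilde X_i+\tilde Z_i\qquad(i=1,\ldots,d)
\]
with independent $\mathcal{CN}(0,1)$ noise entries. Write $\tilde Y(\bs)$ for its output, and set
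\[
\Phi(\bs)\equiv\frac1T I\bigl(X;\tilde Y(\bs)\,\big|\,U,V\bigr),\qquad
e_i(\bs)\equiv\frac1T\,\E\bigl\|\tilde X_i-\E[\tilde X_i\,|\,U,V,\tilde Y(\bs)]\bigr\|^2.
\]
The mutual information over a fixed matrix $H$ depends only on $H^*H$. Hence \eqref{eq:I} is an average over components:
\begin{equation}\label{eq:average}
\cI(a)=\E\,\Phi(a\bl).
\end{equation}
Since $V$ is Haar distributed, $\Phi$ is symmetric in its arguments and $\E\|\tilde X_i\|^2=\E\|X\|^2/M$. The maximum entropy property
of the Gaussian law gives $0\le\Phi(\bs)\le\sum_i\log\bigl(1+s_i\E\|X\|^2/(MT)\bigr)$. In particular,
\begin{equation}\label{eq:maxent}
\cI(a)\le\sfC(aP/M)\qquad\mbox{if }\E\|X\|^2\le TP.
\end{equation}
We use the I-MMSE relation \cite{GSV05}, \cite{PV06} in the following form: $\Phi$ is continuously differentiable on $(0,\infty)^d$,
and $\partial\Phi/\partial s_i=e_i$.

We compare every component with the white Gaussian input of unit power. Define the \emph{gap} $\psi$ and the \emph{slopes} $g_i$ by
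\begin{equation}
\psi(\bs)\equiv\Phi(\bs)-\sum_{i=1}^d\log(1+s_i),\qquad g_i(\bs)\equiv(1+s_i)^2e_i(\bs)-(1+s_i).
\end{equation}
With $A(s)\equiv s/(1+s)$, the I-MMSE relation becomes
\begin{equation}\label{eq:slope}
\frac{\partial\psi}{\partial s_i}(\bs)=g_i(\bs)\,A'(s_i).
\end{equation}
Also $\psi(\bs)\to0$ as $\bs\to\bm0$.

\begin{lemma}[Slopes of a component]\label{lem:comp}
Each $g_i$ is nonincreasing in each of $s_1,\ldots,s_d$, and $-(1+s_i)\le g_i(\bs)\le\E\|X\|^2$.
\end{lemma}

\begin{proof}
For $j\ne i$, lowering $s_j$ degrades the observation, so $e_i$ and $g_i$ are nonincreasing in $s_j$.

Now let $\bs'$ be obtained from $\bs$ by increasing $s_i$ by $\delta>0$. Observing $\tilde Y(\bs')$ is equivalent to observing
$\tilde Y(\bs)$ together with $Y'=\sqrt\delta\,\tilde X_i+Z'$, where $Z'$ is fresh standard noise. Let
$\hat X\equiv\E[\tilde X_i\,|\,U,V,\tilde Y(\bs)]$. The estimator
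\[
\hat X+\frac{\sqrt\delta}{1+s_i+\delta}\bigl(Y'-\sqrt\delta\,\hat X\bigr)
\quad\mbox{has error}\quad
\frac{(1+s_i)(\tilde X_i-\hat X)-\sqrt\delta\,Z'}{1+s_i+\delta}.
\]
Therefore $(1+s_i+\delta)^2e_i(\bs')\le(1+s_i)^2e_i(\bs)+\delta$, which is $g_i(\bs')\le g_i(\bs)$. The two bounds follow from
$e_i\ge0$ and $g_i(\bs)\le g_i(\bm0)=e_i(\bm0)-1$.
\end{proof}

\begin{remark}[Single crossing]\label{rem:crossing}
For $d=1$, Lemma~\ref{lem:comp} says that $\psi$ is a concave function of $A(s)$. This is a form of the single-crossing property of
the MMSE due to Guo, Wu, Shamai and Verd\'u \cite{GWSV11}, who used it to reprove Bergmans' converse. It is also closely related to
Costa's inequality \cite{Cos85}. Our contribution is the averaging that follows.
\end{remark}

%% ====================================================================
\section{Averaging over the Eigenvalues}\label{sec:avg}

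Let $\rho$ be the mean eigenvalue density, that is, $d$ times the density of $\lambda_1$. Define
\begin{equation}
\Psi(a)\equiv\E\,\psi(a\bl)=\cI(a)-\sfC(a),\qquad B(a)\equiv\int_0^\infty\rho(y)A(ay)\,dy.
\end{equation}
We shall prove that $\Psi(a)/B(a)$ is nonincreasing.

\paragraph*{Intuitive picture}
By \eqref{eq:slope}, $\Psi(a)/B(a)$ is a weighted mean of the slopes met while the gain grows from $0$ to $a$, and $\Psi'(a)/B'(a)$ is
a weighted mean of the slopes at gain $a$. For a fixed $\bl$ the slopes only decrease, so one expects the second mean to be the
smaller. The difficulty is that the two means weight the eigenvalues differently: the second favors small eigenvalues. We must
therefore compare slopes that belong to different eigenvalues, and check that the weights can be matched.

\subsection{Conditional Slopes}

For $x,b>0$, let
\begin{equation}
\Gamma(x,b)\equiv\E\bigl[g_1(b\bl)\,\big|\,b\lambda_1=x\bigr].
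\end{equation}
By \eqref{eq:wishart}, this is the mean of $g_1(x,s_2,\ldots,s_d)$ under the density proportional to
\begin{equation}\label{eq:palm}
f_{x,b}(s_2,\ldots,s_d)\equiv\prod_{j=2}^ds_j^\alpha(s_j-x)^2e^{-s_j/b}\prod_{2\le i<j\le d}(s_j-s_i)_+^2
\end{equation}
on $(0,\infty)^{d-1}$, where $t_+\equiv\max\{t,0\}$. We have sorted $s_2,\ldots,s_d$, which is allowed because $g_1$ is symmetric in
them. For $d=1$, simply $\Gamma(x,b)=g_1(x)$. By Lemma~\ref{lem:comp} and dominated convergence, $\Gamma$ is continuous and
\begin{equation}\label{eq:Gbound}
-(1+x)\le\Gamma(x,b)\le\E\|X\|^2.
\end{equation}

\begin{lemma}[Two monotone directions]\label{lem:palm}
For all $x,y>0$, both $\Gamma(by,b)$ and $\Gamma(x,b)$ are nonincreasing in $b$.
\end{lemma}

\begin{proof}
The first claim follows from $\Gamma(by,b)=\E[g_1(b\bl)\,|\,\lambda_1=y]$ and Lemma~\ref{lem:comp}.

For the second, let $d\ge2$. We use the FKG inequality \cite{FKG71}, \cite{KR80}: if a probability density $f$ on a Euclidean space
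satisfies
\begin{equation}\label{eq:mtp}
f(u\vee v)f(u\wedge v)\ge f(u)f(v)\qquad\mbox{for all }u,v,
\end{equation}
where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum, then any two coordinatewise nondecreasing functions have
nonnegative covariance under $f$, provided the expectations exist. Every one-variable factor in \eqref{eq:palm} satisfies
\eqref{eq:mtp} with equality. Every factor $(s_j-s_i)_+^2$ satisfies it because $t_+^2$ is log-concave. Hence $f_{x,b}$ satisfies
\eqref{eq:mtp}.

For $b'>b$, the function $f_{x,b'}$ is $f_{x,b}$ times the increasing function $\exp\{(1/b-1/b')\sum_js_j\}$. Since $g_1(x,\cdot)$ is
bounded and nonincreasing, the FKG inequality gives $\Gamma(x,b')\le\Gamma(x,b)$.
\end{proof}

\subsection{Matching the Weights}

For $x>0$, put
\begin{equation}
q(x)\equiv x\rho(x),\qquad Q(x)\equiv\int_0^xq(t)\,dt,\qquad G(x)\equiv\int_x^\infty\rho(t)\,dt.
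\end{equation}
All three functions are positive. The next lemma contains all that we need to know about $\rho$.

\begin{lemma}[Mean eigenvalue density]\label{lem:laguerre}
For all $M$, $N$ and $x>0$,
\begin{equation}\label{eq:laguerre}
\frac{q(x)}{G(x)}+\frac{x\,q(x)}{Q(x)}\ge1.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:laguerre}. Now fix $a>0$ and let $\omega(z)\equiv aA'(az)=a/(1+az)^2$. Define the probability measures
\begin{equation}
\mu(dz,dy)\equiv\frac{\omega(z)\rho(y)}{B(a)}\,dz\,dy\quad\mbox{on }\{0<z<y\},\qquad
\nu(dy)\equiv\frac{\omega(y)q(y)}{aB'(a)}\,dy\quad\mbox{on }(0,\infty).
\end{equation}
We think of $\mu$ as the law of a random interval $[z,y]$.

\begin{lemma}[Intervals]\label{lem:interval}
For every interval $D\subseteq(0,\infty)$, we have $\mu\{[z,y]\subseteq D\}\le\nu(D)$.
\end{lemma}

\begin{proof}
Let $D$ have endpoints $0\le u<v\le\infty$, and put $\kappa\equiv aB'(a)/B(a)$. Since $y\,\omega(y)=A(ay)(1-A(ay))$, the claim is that
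\begin{equation}\label{eq:Delta}
\Delta(u,v)\equiv\int_u^v\rho(y)\,h(A(ay))\,dy\ge0,\qquad h(t)\equiv t(1-t)-\kappa\,(t-A(au)).
\end{equation}
The function $h$ is concave and $h(A(au))\ge0$. Once it becomes negative to the right of $A(au)$, it therefore stays negative.
Consequently $\Delta(u,v)\ge\min\{0,\Delta(u,\infty)\}$, and it suffices to treat $v=\infty$. By Fubini's theorem,
\begin{equation}\label{eq:tail}
\Delta(u,\infty)=\int_u^\infty\bigl(q(z)-\kappa G(z)\bigr)\omega(z)\,dz,
\end{equation}
and $\Delta(0,\infty)=0$ by the choice of $\kappa$. So let $u>0$.

Put $W(x)\equiv\int_0^xG(t)\,dt=Q(x)+xG(x)$ and $\vartheta\equiv Q/W$. Lemma~\ref{lem:laguerre} states that $qW\ge QG$. This means
both that $q\ge\vartheta G$ and that $\vartheta'=(qW-QG)/W^2\ge0$.

If $\vartheta(u)\ge\kappa$, then $q\ge\kappa G$ on $[u,\infty)$, so \eqref{eq:tail} is nonnegative. If $\vartheta(u)<\kappa$, then
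$Q-\kappa W\le0$ on $(0,u]$. Since $\omega'\le0$, integration by parts gives
\[
\int_0^u(q-\kappa G)\,\omega\,dz=\bigl(Q(u)-\kappa W(u)\bigr)\omega(u)-\int_0^u(Q-\kappa W)\,\omega'\,dz\le0.
\]
Together with $\Delta(0,\infty)=0$, this again shows that \eqref{eq:tail} is nonnegative.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:power}}

\emph{Step 1: The two means.} By \eqref{eq:slope} and symmetry,
\begin{equation}\label{eq:Psiprime}
\Psi'(b)=\int_0^\infty\rho(y)\,yA'(by)\,\Gamma(by,b)\,dy.
\end{equation}
The partial derivatives of $\psi$ are bounded, which justifies differentiation under the expectation and the use of Fubini's theorem
below. Fix $a>0$ and put $\gamma(y)\equiv\Gamma(ay,a)$. We evaluate \eqref{eq:Psiprime} at $b=a$. We also integrate it over $0<b<a$,
using $\Psi(0+)=0$ and the substitution $z=by/a$. The results are
\begin{equation}\label{eq:means}
\frac{\Psi'(a)}{B'(a)}=\int\gamma\,d\nu,\qquad
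\frac{\Psi(a)}{B(a)}=\int\Gamma\Bigl(az,\frac{az}y\Bigr)\,\mu(dz,dy).
\end{equation}

\emph{Step 2: Comparison of slopes.} For $z\le t\le y$, the two parts of Lemma~\ref{lem:palm} give in turn
\[
\Gamma\Bigl(az,\frac{az}y\Bigr)\ge\Gamma\Bigl(at,\frac{at}y\Bigr)\ge\Gamma(at,a)=\gamma(t).
\]
Hence the second integrand in \eqref{eq:means} is at least $\bar\gamma(z,y)\equiv\max_{t\in[z,y]}\gamma(t)$.

\emph{Step 3: Comparison of weights.} Let $\xi\in\R$. If $\bar\gamma(z,y)\le\xi$, then $[z,y]$ lies in a connected component of
$\{t>0:\gamma(t)\le\xi\}$ that has positive length. There are at most countably many such components. Summing
Lemma~\ref{lem:interval} over them yields
\[
\mu\{\bar\gamma\le\xi\}\le\nu\{\gamma\le\xi\}.
\]
Thus $\bar\gamma$ under $\mu$ is stochastically at least as large as $\gamma$ under $\nu$. Both are integrable by \eqref{eq:Gbound}.
It follows that
\[
\frac{\Psi(a)}{B(a)}\ge\int\bar\gamma\,d\mu\ge\int\gamma\,d\nu=\frac{\Psi'(a)}{B'(a)}.
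\]
As $B$ and $B'$ are positive, $\Psi/B$ is nonincreasing. In particular, for every pair $(U,X)$ and all $0<a<a'$,
\begin{equation}\label{eq:sign}
\cI(a)<\sfC(a)\quad\Longrightarrow\quad\cI(a')<\sfC(a').
\end{equation}

\emph{Step 4: Scaling.} Let $0<a<a'$ and $p>p(a)$, so that $\cI(a)<\sfC(ap)$. Applying \eqref{eq:sign} to $(U,X/\sqrt p)$ at the
gains $ap$ and $a'p$, we get $\cI(a')<\sfC(a'p)$, that is, $p(a')<p$. Letting $p\downarrow p(a)$ completes the proof.\hfill$\Box$

%% ====================================================================
\section{Proof of the Coding Theorem}\label{sec:proof}

For the capacity region alone, Fano's inequality would suffice below. The strong converse needs the following sharper statement,
proved in Appendix~\ref{app:fano}.

\begin{lemma}[Fano's inequality for nonvanishing error]\label{lem:fano}
Fix $\eta>0$ and a receiver $k$. Consider codes satisfying \eqref{eq:cost}, with an arbitrary distribution of the message tuple
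$J=(J_1,\ldots,J_K)$. Suppose that receiver $k$ is correct with conditional probability at least $\eta$ given each value in the
support of $J$. Then $\Ent(J_k\,|\,O_k^n)=o(n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Direct part.} Use superposition coding \cite{Cov72}, \cite{Ber73} with independent layers, where layer $k$ has i.i.d.\
$\mathcal{CN}(0,p_k-p_{k-1})$ entries. As usual, an arbitrarily small reduction of power takes care of \eqref{eq:cost}. Receiver $j$
decodes layers $K,K-1,\ldots,j$ in this order. Given layers $k+1,\ldots,K$, the information that layer $k$ conveys to receiver $j$ is
$\sfC(a_jp_k)-\sfC(a_jp_{k-1})$ per channel use. This is nondecreasing in $a_j$, so among $j\le k$ it is smallest at $j=k$. Hence
$\Pi(\ba)$ is contained in the capacity region.

\smallskip\noindent\emph{Converse part.} Consider codes of rate $\bR$ with $\liminf_n\varepsilon_n<1$. We show that $\bR\in\Pi(\ba)$,
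which proves both the converse and the strong converse. Pass to a subsequence on which $1-\varepsilon_n\ge2\eta>0$.

\emph{(a) Expurgation.} For at least a fraction $\eta$ of the message tuples, all receivers are correct with probability at least
$\eta$. Let $J$ now be uniform on these tuples, and write $J_{>k}\equiv(J_{k+1},\ldots,J_K)$. By the chain rule,
\[
\Ent(J_k\,|\,J_{>k})\ge\Ent(J)-\sum_{j\ne k}\log L_{j,n}\ge\log L_{k,n}+\log\eta.
\]
Lemma~\ref{lem:fano} then gives
\begin{equation}\label{eq:multi}
\log L_{k,n}\le I(J_k;O_k^n\,|\,J_{>k})+o(n).
\end{equation}

\emph{(b) Single-letterization.} Each inequality \eqref{eq:multi} involves only one receiver. We may therefore assume that all
receivers have the same fading matrices, and that $Y_{k+1,i}$ is $\sqrt{a_{k+1}/a_k}\,Y_{k,i}$ plus fresh Gaussian noise of variance
$1-a_{k+1}/a_k$. For $0\le k\le K$, let
\[
U_{k,i}\equiv\bigl(J_{>k},O_{k+1}^{i-1},\ldots,O_K^{i-1}\bigr),
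\]
so that $U_{K,i}$ is trivial and $U_{0,i}$ determines $X_i$. The past outputs of receivers $k+1,\ldots,K$ are generated from
$O_k^{i-1}$ by independent noise. Hence
\begin{align*}
I(J_k;O_k^n\,|\,J_{>k})&=\sum_{i=1}^nI(J_k;O_{k,i}\,|\,U_{k,i},O_k^{i-1})\le\sum_{i=1}^nI(U_{k-1,i};O_{k,i}\,|\,U_{k,i})\\
&=\sum_{i=1}^n\bigl[I(X_i;O_{k,i}\,|\,U_{k,i})-I(X_i;O_{k,i}\,|\,U_{k-1,i})\bigr],
\end{align*}
where the last step uses the Markov chain $U_{k,i}\to U_{k-1,i}\to X_i\to O_{k,i}$. Let $\tau$ be an independent uniform index in
$\{1,\ldots,n\}$, and let $\cI_k$ be the function \eqref{eq:I} for $X=X_\tau$ and $U=(\tau,U_{k,\tau})$. Then $\cI_0\equiv0$ and
\begin{equation}\label{eq:single}
\frac1{nT}\log L_{k,n}\le r_{k,n}+o(1),\qquad r_{k,n}\equiv\cI_k(a_k)-\cI_{k-1}(a_k)\ge0.
\end{equation}

\emph{(c) Choice of the powers.} Following Bergmans \cite{Ber74}, define $p_k$ for $0\le k<K$ by
$\cI_k(a_{k+1})=\sfC(a_{k+1}p_k)$, and put $p_K\equiv P/M$. Then $p_0=0$. We have $\cI_k(a_k)\le\sfC(a_kp_k)$, by
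Theorem~\ref{thm:power} for $1\le k<K$ and by \eqref{eq:maxent} for $k=K$. Consequently
\[
0\le r_{k,n}\le\sfC(a_kp_k)-\sfC(a_kp_{k-1}).
\]
This forces $p_{k-1}\le p_k$, and so $(r_{1,n},\ldots,r_{K,n})\in\Pi(\ba)$. By compactness, these points have a limit point in
$\Pi(\ba)$. By \eqref{eq:single}, it is coordinatewise at least $\bR$. Hence $\bR\in\Pi(\ba)$.
\end{proof}

%% ====================================================================
\section{Rank-One Channels with General Fading}\label{sec:rankone}

When there is only one eigenvalue, the averaging is much simpler and applies to many fading laws. Replace \eqref{eq:channel} by
\begin{equation}\label{eq:rankone}
Y_k=\sqrt{S_k}\,v_k^*X+Z_k\in\C^{1\times T}.
\end{equation}
Here $v_k$ is uniform on the unit sphere of $\C^M$, and $S_k\ge0$ is independent of $v_k$ with $0<\E\log(1+S_k)<\infty$. The pairs
$(S_k,v_k)$ are i.i.d.\ over blocks and known to receiver $k$. For $M=1$, the model also covers receivers with any numbers of antennas,
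by maximum-ratio combining. Put
\[
G_k(s)\equiv\Pr\{S_k>s\},\qquad\sfC_k(p)\equiv\E\log(1+pS_k).
\]

\begin{theorem}\label{thm:rankone}
Suppose that the gains are ordered in hazard rate, that is,
\begin{equation}\label{eq:hazard}
G_k(t)\,G_{k+1}(s)\ge G_k(s)\,G_{k+1}(t)\qquad\mbox{for all real }s<t\mbox{ and }1\le k<K.
\end{equation}
Then the capacity region of \eqref{eq:rankone} is the set of $\bR\in\R_+^K$ such that $R_k\le\sfC_k(p_k)-\sfC_k(p_{k-1})$ for all $k$,
for some $0=p_0\le\cdots\le p_K=P/M$.
\end{theorem}

\begin{remark}[Scope of Theorem~\ref{thm:rankone}]\label{rem:rankone}
Condition \eqref{eq:hazard} holds for $S_k=a_kS$ whenever $S>0$ and $\log\Pr\{S>e^y\}$ is concave in $y$. This is the case if $S$ or
$\log S$ has a log-concave density, and so includes Rician, Nakagami and log-normal fading. The condition also holds for gamma gains
whose shapes and scales are both nonincreasing in $k$. The proof uses only single crossing and is close in spirit to \cite{JV11}. We
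have not found the statement in the literature. By \cite{AZ12}, degradedness alone cannot replace \eqref{eq:hazard}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
Taking $s<0$ in \eqref{eq:hazard} gives $G_k\ge G_{k+1}$. We may thus realize all gains as quantiles of one uniform variable, so that
$S_1\ge\cdots\ge S_K$, and use one direction $v$ for all users. Revealing the uniform variable to a receiver that knows its own gain
changes no mutual information. The channel is then degraded, and the direct part is as in Theorem~\ref{thm:main}.

For the converse, Fano's inequality gives \eqref{eq:multi}, and step (b) is unchanged. Use Sec.~\ref{sec:comp} with $d=1$. For a pair
$(U,X)$, the information per channel use at receiver $k$ is $\E\Phi(S_k)$, and it is at most $\sfC_k(P/M)$ if $\E\|X\|^2\le TP$. Put
\[
\Psi_k\equiv\E\psi(S_k)=\int_0^\infty g_1A'G_k\,ds,\qquad B_k\equiv\int_0^\infty A'G_k\,ds>0.
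\]
The integrals converge absolutely by Lemma~\ref{lem:comp}. By the same lemma and \eqref{eq:hazard},
\[
\Psi_{k+1}B_k-\Psi_kB_{k+1}=\iint_{0<s<t}\bigl(g_1(s)-g_1(t)\bigr)\bigl(G_k(t)G_{k+1}(s)-G_k(s)G_{k+1}(t)\bigr)A'(s)A'(t)\,ds\,dt\ge0.
\]
Hence $\Psi_{k+1}<0$ implies $\Psi_k<0$. Condition \eqref{eq:hazard} is invariant under a common scaling of the gains. Scaling as in
Step~4 of the proof of Theorem~\ref{thm:power}, we conclude that $\E\Phi(S_{k+1})=\sfC_{k+1}(p)$ implies $\E\Phi(S_k)\le\sfC_k(p)$.
This is the implication required in step (c).
\end{proof}

%% ====================================================================
\section{Quasi-Static Path Gains}\label{sec:mixed}

We return to \eqref{eq:channel} and add slow shadowing. The vector $\ba$ is drawn once from a Borel probability measure $w$ on
$(0,\infty)^K$ and is known at all terminals, while the matrices $H_{k,i}$ remain unknown to the transmitter. The code may depend on
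$\ba$, but the numbers of messages may not. Its error probability $\varepsilon_{\ba,n}$ is required to be measurable in $\ba$, and
\begin{equation}\label{eq:avgerr}
\varepsilon_n=\int\varepsilon_{\ba,n}\,dw(\ba).
\end{equation}
For an unsorted vector $\ba$, the region $\Pi(\ba)$ is defined by relabeling the users.

\begin{theorem}\label{thm:mixed}
For every $0\le\varepsilon<1$, the $\varepsilon$-capacity region of this mixed BC is
\[
\cO(\varepsilon)\equiv\bigl\{\bR\in\R_+^K:\ w\{\ba:\bR\notin\Pi(\ba)\}\le\varepsilon\bigr\}.
\]
\end{theorem}

\begin{proof}
\emph{Direct part.} Let $\bR\in\cO(\varepsilon)$ and $\delta>0$. Obtain $\tilde{\ba}$ by rounding each $a_k$ down to an integer power
of $e^\delta$. This preserves the weak order of the gains and lowers each bound in \eqref{eq:region} by at most $d\delta$. For each of
the countably many $\tilde{\ba}$, take a best codebook with $L_{k,n}=\lceil e^{nT(R_k-2d\delta)_+}\rceil$ messages. Let each receiver
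decode its own message by maximum likelihood for its true gain. It then does at least as well as it would at the rounded gain, whose
channel is degraded. By the direct part of Theorem~\ref{thm:main}, $\varepsilon_{\ba,n}\to0$ whenever $\bR\in\Pi(\ba)$. Dominated
convergence in \eqref{eq:avgerr} gives $\limsup_n\varepsilon_n\le\varepsilon$. Now let $\delta\downarrow0$.

\smallskip\noindent\emph{Converse part.} With the strong converse available, the argument of Han and Yagi \cite{HY26} applies. For
codes of rate $\bR$, Theorem~\ref{thm:main} gives $\varepsilon_{\ba,n}\to1$ whenever $\bR\notin\Pi(\ba)$. Fatou's lemma in
\eqref{eq:avgerr} gives $\liminf_n\varepsilon_n\ge w\{\ba:\bR\notin\Pi(\ba)\}$. Finally, each $\Pi(\ba)$ is closed, so a second use of
Fatou's lemma shows that this outage probability is lower semicontinuous in $\bR$. Thus $\cO(\varepsilon)$ is closed and contains the
$\varepsilon$-capacity region.
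\end{proof}

%% ====================================================================
\section{Concluding Remarks}\label{sec:conc}

Superposition of white Gaussian codebooks achieves the capacity region of the i.i.d.\ Rayleigh fading BC without transmitter CSI,
whenever the receivers have equally many antennas. The proof of Theorem~\ref{thm:power} uses three properties of the fading law:
unitary invariance, the monotonicity of the conditional densities \eqref{eq:palm} in the scale $b$, and inequality
\eqref{eq:laguerre}. Other matrix ensembles can be tested against the same three conditions.

We have not solved the fading BC for arbitrary fading laws. Nondegraded channels lie outside our argument. So do Rayleigh channels
with $M\ge2$ in which the receivers have different numbers of antennas, since their eigenvalue laws are not scaled copies of one
another.

%% ====================================================================
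\appendices
\section{Proof of Lemma~\ref{lem:laguerre}}\label{app:laguerre}

Let
\[
\varphi_k(x)\equiv(-1)^k\sqrt{k!/(k+\alpha)!}\;x^{\alpha/2}e^{-x/2}L_k^{(\alpha)}(x)
\]
be the orthonormal Laguerre functions. Then $\rho=\sum_{k=0}^{d-1}\varphi_k^2$ \cite{Tel99}. Put
\[
m\equiv M+N=2d+\alpha,\qquad c\equiv\sqrt{MN},\qquad x_\pm\equiv m\pm2c,
\]
so that $x_-\ge0$, $x_+\ge4$ and $x_-x_+=\alpha^2$. Write $\mathsf D\equiv x\,\frac{d}{dx}$. The differential equation, the
differentiation formulas and the Christoffel--Darboux formula for Laguerre polynomials \cite[Sec.~5.1]{Sze75} read
\begin{gather}
\mathsf D^2\varphi_k=\Omega_k\varphi_k,\qquad4\Omega_k(x)\equiv x^2-2(2k+\alpha+1)x+\alpha^2,\label{eq:ode}\\
\mathsf D\varphi_d=\tfrac{m-x}2\,\varphi_d+c\,\varphi_{d-1},\qquad
\mathsf D\varphi_{d-1}=-c\,\varphi_d-\tfrac{m-x}2\,\varphi_{d-1},\label{eq:system}\\
\rho=c\,(\varphi_d'\varphi_{d-1}-\varphi_d\varphi_{d-1}').\label{eq:cd}
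\end{gather}
For $k\le d-1$ we have $2k+\alpha+1\le m-1$, and therefore
\begin{equation}\label{eq:Omega}
4\Omega_k(x)\ge(x-x_-)(x-x_+)+2x.
\end{equation}

\emph{(a) The range $0<x\le x_-$.} Let $k\le d-1$. Here $\Omega_k\ge0$, so
$\mathsf D(\varphi_k\mathsf D\varphi_k)=(\mathsf D\varphi_k)^2+\Omega_k\varphi_k^2\ge0$. Since $\varphi_k\mathsf D\varphi_k\to0$ as
$x\downarrow0$, each $\varphi_k^2$ is nondecreasing on this range, and so is $\rho$. Hence
\begin{equation}\label{eq:left}
Q(x)\le\tfrac12\,x\,q(x)\qquad(0\le x\le x_-),
\end{equation}
which implies \eqref{eq:laguerre} on this range.

\emph{(b) The range $x\ge x_+$.} Here $\Omega_k\ge1$ for $k\le d-1$, by \eqref{eq:Omega}. The function
$h_k\equiv\varphi_k\mathsf D\varphi_k+\varphi_k^2$ satisfies $\mathsf Dh_k\ge(\mathsf D\varphi_k+\varphi_k)^2\ge0$ and tends to zero at
infinity. Thus $h_k\le0$, and $\mathsf D(x^2\varphi_k^2)=2x^2h_k\le0$. It follows that $x^2\rho(x)$ is nonincreasing, whence
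\begin{equation}\label{eq:right}
G(x)\le x^2\rho(x)\int_x^\infty\frac{dt}{t^2}=q(x)\qquad(x\ge x_+).
\end{equation}
This implies \eqref{eq:laguerre} on this range.

\emph{(c) The range $x_-<x<x_+$.} Substituting \eqref{eq:system} into \eqref{eq:cd}, and then differentiating with the help of
\eqref{eq:system}, gives the known identities (cf.\ \cite{HT03})
\[
q=c^2(\varphi_d^2+\varphi_{d-1}^2)+c\,(m-x)\,\varphi_d\varphi_{d-1},\qquad q'=-c\,\varphi_d\varphi_{d-1}.
\]
They can be combined into two squares:
\[
q+(x_+-x)\,q'=c^2(\varphi_d-\varphi_{d-1})^2,\qquad q-(x-x_-)\,q'=c^2(\varphi_d+\varphi_{d-1})^2.
\]
Hence, on $(x_-,x_+)$, the function $q(t)/(x_+-t)$ is nondecreasing and $q(t)/(t-x_-)$ is nonincreasing. Fix $x$ in this interval, and
put $\ell\equiv x-x_-$ and $r\equiv x_+-x$.

For $x_-\le t\le x$ we have $q(t)\le q(x)(x_+-t)/r$. Using \eqref{eq:left} at $x_-$, we obtain
\[
Q(x)\le\frac{q(x)}r\Bigl[\frac{x_-(\ell+r)}2+\ell\Bigl(r+\frac\ell2\Bigr)\Bigr]\le x\,q(x)\,\frac{2r+\ell}{2r}.
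\]
For $x\le t\le x_+$ we have $q(t)\le q(x)(t-x_-)/\ell$, and in particular $\rho(t)\le q(x)/\ell$. Using \eqref{eq:right} at $x_+$, we
obtain
\[
G(x)\le\frac{q(x)}\ell\,r+q(x_+)\le q(x)\,\frac{2r+\ell}\ell.
\]
The left-hand side of \eqref{eq:laguerre} is therefore at least $\frac\ell{2r+\ell}+\frac{2r}{2r+\ell}=1$.\hfill$\Box$

\section{Proof of Lemma~\ref{lem:fano}}\label{app:fano}

We follow the semigroup method of \cite{LHV20}, with a heavy-tailed reference measure to accommodate unbounded inputs. A measure is
identified with the operator that integrates a function against it. The reverse hypercontractive inequality of Mossel, Oleszkiewicz and
Sen \cite{MOS13} implies the following. If $\pi=\bigotimes_i\pi_i$ is a product probability measure, $f$ is an indicator function,
$t>0$, and $\mathsf T_t\equiv\bigotimes_i\bigl(e^{-t}\mathrm{Id}+(1-e^{-t})\pi_i\bigr)$, then
\begin{equation}\label{eq:rhc}
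\int\log\mathsf T_tf\,d\pi\ge\frac1{1-e^{-t}}\log\int f\,d\pi.
\end{equation}

Let $\pi_x$ be the law of $(H,\sqrt{a_k}Hx+Z)$. Let $\sigma$ be the probability measure with density proportional to
$(1+\|H\|^2+\|Y\|^2)^{-e_0}$, where $e_0\equiv NM+NT+1$. The density of $\pi_x$ is a constant times $\exp(-\|H\|^2-\|Z\|^2)$, and
$\|Y\|^2\le2\|Z\|^2+2a_k\|H\|^2\|x\|^2$. Hence
\[
\pi_x\le\zeta(x)\,\sigma,\qquad\zeta(x)\equiv c_0(1+\|x\|^2)^{e_0},
\]
for a constant $c_0$ that does not depend on $x$. For $\beta>\max\{1,c_0\}$ there is a finite $\delta(\beta)$ with
$\bigl(\log(\zeta(x)/\beta)\bigr)_+\le\delta(\beta)\|x\|^2$ for all $x$, and it can be chosen so that $\delta(\beta)\to0$ as
$\beta\to\infty$.

Define $\Lambda\equiv\bigotimes_{i=1}^n\bigl(e^{-t}\mathrm{Id}+(1-e^{-t})\beta\sigma\bigr)$, which does not depend on the codeword. Let
$f_j$ be the indicator of the decoding region of message $j$ at receiver $k$. These regions are disjoint, so
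$\sum_j\Lambda f_j\le e^{nt\beta}$. Thus $j\mapsto e^{-nt\beta}\Lambda f_j(O_k^n)$ has total mass at most one, and
\begin{equation}\label{eq:gibbs}
\Ent(J_k\,|\,O_k^n)\le nt\beta-\E\log\Lambda f_{J_k}(O_k^n).
\end{equation}
Condition on a value of $J$, with codeword $(x_1,\ldots,x_n)$, and take $\pi_i=\pi_{x_i}$. By \eqref{eq:cost},
\[
\mathsf T_tf_j\le\prod_{i=1}^n\max\{1,\zeta(x_i)/\beta\}\;\Lambda f_j\le e^{nTP\delta(\beta)}\,\Lambda f_j.
\]
Combining this with \eqref{eq:rhc} and \eqref{eq:gibbs} gives
\[
\Ent(J_k\,|\,O_k^n)\le nt\beta+nTP\,\delta(\beta)+\frac{\log(1/\eta)}{1-e^{-t}}.
\]
Take $t=n^{-1/2}$, divide by $n$, and let first $n\to\infty$ and then $\beta\to\infty$.\hfill$\Box$

\end{document}
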